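\documentclass[12pt, a4paper, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dproj}{\textup{d}_{\textup{p}}}

\begin{document}
\sloppy
\title{On the ergodic components of the periodic wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every periodic Ehrenfest wind-tree table and almost every direction, the ergodic components of the billiard flow are the level sets of a continuous first integral with values in a two-dimensional torus. Almost every level set is minimal and carries a unique invariant Radon measure up to scaling, and no level set carries more than a bounded number of ergodic ones. This determines the ergodic decomposition, which K. Fr\k{a}czek and C. Ulcigrai showed to be non-trivial in \cite{FU}.
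\end{abstract}

\maketitle

\section{Introduction}

The \emph{periodic wind-tree model} is the billiard in the table $\mathcal{T}(a,b)$ obtained by removing from the plane the $\Z^2$-translates of the rectangle $(0,a)\times(0,b)$, where $0<a,b<1$. It was introduced by J. Hardy and J. Weber \cite{HaW} as a variant of a model of P. and T. Ehrenfest \cite{EE}. A trajectory with initial angle $\theta\in(0,\pi/2)$ only uses the four velocities $\pm e^{\pm i\theta}$. The corresponding part of the phase space is an infinite translation surface $W$, and the billiard defines an area-preserving flow $\varphi^\theta$ on it. We call a trajectory \emph{regular} if it never hits a corner. By an \emph{invariant Radon measure} we mean a locally finite Borel measure on $W$ which is carried by the regular trajectories and is invariant under $\varphi^\theta$.

Since $W$ is a $\Z^2$-cover of a compact translation surface, the model can be studied by renormalization. For every table and almost every direction, the flow is recurrent, by a theorem of A. Avila and P. Hubert \cite{AH}, and has diffusion rate $2/3$, by a theorem of V. Delecroix, P. Hubert and S. Leli\`evre \cite{DHL}.

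Unlike a typical flow on a compact translation surface, however, $\varphi^\theta$ is not ergodic. K. Fr\k{a}czek and C. Ulcigrai \cite{FU} showed that it has uncountably many ergodic components for almost every table and direction, and non-ergodicity in almost every direction is now known for all tables (see \cite{CE, FH}). More recently, Y. Tumarkin \cite{Tum2} constructed explicit continuous invariant functions. He used them to show that orbit closures have Hausdorff dimension less than $2$ for a class of directions which are periodic under renormalization.

These results produce invariant sets, but they do not say whether these sets can be divided further. Thus they leave open what the ergodic components and the typical orbit closures are. To our knowledge, the ergodic decomposition has only been described for exceptional directions, such as the rational ones considered by J.-P. Conze and E. Gutkin \cite{CG}.

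More generally, one can ask for all the ergodic invariant Radon measures. This problem was raised for skew products by J. Aaronson, H. Nakada, O. Sarig and R. Solomyak \cite{ANSS}. For periodic translation surfaces it has been solved for special surfaces or special directions (see, e.g., \cite{ANSS, PS, Hoo, Tum1}, and \cite{ACRT} for self-similar wind-tree flows). The answer there is given by the \emph{Maharam measures}, which are rescaled by the deck transformations. For Baire-generic aperiodic tables, see \cite{MT}.

In this article we determine the ergodic components for every table and almost every direction, and we classify the ergodic invariant Radon measures up to a finite ambiguity.

\begin{theorem}
\label{thm:main}
For every $(a,b)\in(0,1)^2$ there exists $N\geq 1$ such that, for a.e. $\theta$, there is a continuous map $h:W\to\T^2$, constant along the trajectories of $\varphi^\theta$, with the following properties.
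\begin{enumerate}[(i)]
\item For a.e. $p\in W$, the level set $h^{-1}(h(p))$ carries exactly one non-zero invariant Radon measure, up to scaling. Moreover, every trajectory in this level set is regular and dense in it.
\item Every ergodic invariant Radon measure is carried by a level set of $h$, and every level set carries at most $N$ of them, up to scaling.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:components}
For every $(a,b)$ and a.e. $\theta$, the ergodic components of the area are its conditional measures on the level sets of $h$. In particular, every measurable invariant function coincides a.e. with a function of $h$.
\end{corollary}

The existence of continuous first integrals is not new. They come from the stable space of the Kontsevich-Zorich cocycle, as in \cite{FU, Tum2}, by a mechanism going back to \cite{Zor, MMY}. What is new is that there are no further invariants. For example, $h$ does not change when the velocity is reversed, so that a typical trajectory accumulates on its own time reversal. We do not determine the exact number of ergodic measures on the level sets not covered by (i).

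The proof adapts the argument by which F. Trujillo \cite{Tru} shows that an affine interval exchange with typical rotation number and central-stable log-slope vector is determined by these data. There, the possible length vectors form a nested intersection of cones, defined by Rauzy-Veech matrices twisted by the slopes. At the times given by the Bounded Central Condition of \cite{TU}, the twisting is bounded and a positive block occurs. Each such block contracts the projective metric by a definite factor, and the uncontrolled matrices in between do not expand it.

For the wind-tree model the renormalization matrices are twisted by the deck group, and hence are infinite. Restricting to a level set of $h$ plays the role of the central-stable assumption: along a sequence of times, it makes the relevant matrices bounded in size (Proposition \ref{prop:bounded}). Positivity, which in \cite{Tru} is inherited from the untwisted cocycle, is lost in this restriction, and we have to construct a positive block geometrically (Proposition \ref{prop:block}). For this we use an analogue of the map from a surface to its Jacobian studied for pseudo-Anosov maps in \cite{Fra, Fat, Boy2}. The use of one small fibre of this map to control almost all the others is modelled on the magic blocks of symbolic dynamics (see \cite{AQ}).

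\section{The wind-tree model and the Teichm\"uller flow}
\label{sc:background}

In this section we fix the notation, state the results that we quote, and construct the map $h$.

\subsection{The surfaces}

\subsubsection*{A surface of genus two}
Let $P=\mathcal{T}(a,b)/\Z^2$, which is a torus with a rectangular hole, and let $S(a,b)$ consist of two copies of $P$ glued along their boundaries. We use the complex coordinate of the plane on one copy and its conjugate on the other. This makes $S(a,b)$ a half-translation surface of genus two with four cone points of angle $3\pi$, that is, an element of the stratum $\mathcal{Q}(1^4)$. Its straight lines are the unoriented billiard trajectories in $P$.

The reflections of $P$ in the two axes of the hole, composed with the exchange of the copies, are commuting involutions $\sigma,\sigma'$ with derivative $\pm\textup{Id}$. Each has two fixed points. Their product $J$ is the hyperelliptic involution. It acts by $-\textup{Id}$ on homology, and none of its six fixed points is a cone point.

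\subsubsection*{Covers}
For $Y\in\mathcal{Q}(1^4)$ we write
\[ \Lambda=H_1(Y,\Z),\qquad V=H^1(Y,\R),\qquad V^*=H_1(Y,\R). \]
We denote by $\hat Y$ the cover of $Y$ with deck group $\Lambda$, and by $\tilde Y$ the orientation double cover of $\hat Y$. The latter is a translation surface, on which $\Lambda$ acts and the vertical flow is defined.

Let $S$ be $S(a,b)$, rotated so that the direction $\theta$ becomes vertical. Let $\Lambda_0$ be the kernel of the map $\Lambda\to H_1(P,\Z)=\Z^2$ induced by folding $S$ onto $P$. It has rank two, is $\sigma$-invariant, and is isotropic for the intersection form. The quotient $\hat S/\Lambda_0$ is the double of $\mathcal{T}(a,b)$. Hence
\[ W=\tilde S/\Lambda_0, \]
and $\varphi^\theta$ is the vertical flow.

\subsubsection*{Rectangles and crossings}
A \emph{rectangle} is an embedded closed Euclidean rectangle, with horizontal and vertical sides, which contains no cone point. Its \emph{sections} are its horizontal segments of full width.

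A \emph{crossing} of a rectangle $R$ by a rectangle $R'$ is a rectangle $D\subseteq R\cap R'$ which has the height of $R$ and the width of $R'$, and which avoids the vertical sides of $R$ and the horizontal sides of $R'$. Distinct crossings are disjoint. Once the vertical direction is oriented in both $R$ and $R'$, each crossing has a \emph{sign}, which is $+$ if the two orientations agree on it and $-$ otherwise. Crossings and their signs persist under small perturbations.

\subsection{Orbit closures}
\label{sc:orbits}

Surfaces are rescaled to have unit area whenever needed. Let $\cL\subseteq\mathcal{Q}(1^4)$ be the locus obtained by deforming $S(a,b)$ while keeping the symmetries $\sigma,\sigma'$. It does not depend on $(a,b)$. Taking the quotient by these symmetries, we see that it is parametrized by a connected finite cover of $\mathcal{Q}(1,-1^5)$, the stratum of hyperelliptic quotients of surfaces in $\mathcal{H}(2)$.

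From now on we fix $(a,b)$ and denote by $\cM$ the $SL(2,\R)$-orbit closure of $S(a,b)$. By a theorem of C. McMullen \cite{McM}, every orbit in $\mathcal{H}(2)$ is closed or dense. Thus either $\cM$ is a closed orbit and $S(a,b)$ is a Veech surface, or $\cM=\cL$ (see also \cite{DHL}). In both cases $\cM$ contains a Veech surface
\[ S_0=S(a_0,b_0), \]
since in the second case we can take $a_0=b_0=1/2$. We denote by $\mu$ the $SL(2,\R)$-invariant probability measure on $\cM$ in the Lebesgue class. It has full support and is ergodic for the Teichm\"uller flow $g_t=\textup{diag}(e^t,e^{-t})$.

We identify the points of $g_tY$ with those of $Y$. We write $d_t$ for the flat distance on $g_t\hat Y$ and $\|\cdot\|_t$ for the Hodge norm of $g_tY$, on $V$ or on $V^*$. For $c\neq0$, the function $t\mapsto\log\|c\|_t$ is $1$-Lipschitz \cite{For}.

\subsubsection*{Convergence}
If $Y_k\to Y$ in $\cM$, we fix homeomorphisms $Y_k\to Y$ which are affine on the triangles of a triangulation and whose derivatives tend to $\pm\textup{Id}$. We use them to identify the homology groups. Their lifts $\psi_k:\hat Y_k\to\hat Y$ are defined up to $\Lambda$. Through these maps, every rectangle in $\hat Y$ is a limit of rectangles in $\hat Y_k$. The Hodge norms of $g_sY_k$, and the primitives of its harmonic forms, converge to those of $g_sY$, locally uniformly in $s$ and on the surface.

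\subsection{Oseledets spaces of the Kontsevich-Zorich cocycle}
\label{sc:oseledets}

For $Y\in\cL$, let $V=V_1\oplus V_2$ be the decomposition into eigenspaces of $\sigma$. These are rational symplectic planes, orthogonal for all the norms $\|\cdot\|_t$. They are the two bundles which contain the classes defining the cover $W$. By \cite{DHL}, which relies on \cite{EKZ}, the Lyapunov exponents of each of them are $\pm\lambda$, with
\[ \lambda=2/3, \]
for the orbit closure of any of the surfaces $S(a,b)$.

We say that $Y\in\cM$ is \emph{generic} if $(g_tY)_{t\geq0}$ equidistributes with respect to $\mu$ and there are lines $E_i^+\subseteq V_i$, for $i=1,2$, such that
\[ \lim_{t\to+\infty}\frac1t\log\|c\|_t=\begin{cases}-\lambda & \text{if } c\in E_i^+\setminus\{0\},\\ \phantom{-}\lambda & \text{if } c\in V_i\setminus E_i^+.\end{cases} \]
J. Chaika and A. Eskin \cite[Theorems 1.1 and 1.2]{CE} proved that almost every rotation of any translation surface equidistributes in its orbit closure and satisfies the conclusion of Oseledets' theorem. Applied to the orientation cover of $S(a,b)$, this shows that \emph{$S$ is generic for a.e. $\theta$}.

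The orbit of a generic $Y$ is dense in $\cM$ and, in particular, recurrent. Hence $Y$ has no vertical saddle connection, and the vertical flow on its orientation cover is minimal and, by Masur's criterion \cite{Mas}, uniquely ergodic.

Let $E^+=E_1^+\oplus E_2^+$, and let $\rho^+:V^*\to(E^+)^*$ be the restriction map. If $\Lambda'\subseteq\Lambda$ is a $\sigma$-invariant isotropic subgroup of rank two, then
\begin{equation}
\label{eq:transverse}
\rho^+ \text{ maps } \Lambda'\otimes\R \text{ isomorphically onto } (E^+)^*.
\end{equation}
Indeed, the annihilator of $\Lambda'$ is a rational $\sigma$-invariant Lagrangian plane, and thus the sum of a rational line of $V_1$ and a rational line of $V_2$. The lines $E_i^+$ are irrational, because the norms of non-zero integer classes are bounded below over compact subsets of $\cM$. So the annihilator meets $E^+$ trivially.

Reversing time, which amounts to rotating $Y$ by $\pi/2$, we define $E^-$ and $\rho^-$ in the same way. We say that $Y$ is \emph{bi-generic} if it is generic in both time directions and $V=E^+\oplus E^-$. This holds for $\mu$-a.e. $Y$.

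\subsection{First integrals}
\label{sc:integrals}

Given $p,q\in\hat Y$, we define $A_t(p,q)\in V^*$ by
\[ \langle c,A_t(p,q)\rangle=\int_p^q\omega_{c,t}, \]
where $\omega_{c,t}$ is the lift of the harmonic form on $g_tY$ in the class $c$. Then $A_t(p,\gamma q)=A_t(p,q)+\gamma$ for $\gamma\in\Lambda$.

\begin{lemma}
\label{lem:AJ}
For every compact set $\cK\subseteq\cM$ there is $C>0$ such that, if $g_sY,g_tY\in\cK$ and $p,q\in\hat Y$, then
\begin{enumerate}[(i)]
\item $C^{-1}d_t(p,q)-C\leq\|A_t(p,q)\|_t\leq C\,d_t(p,q)+C$,
\item $\|A_t(p,q)-A_s(p,q)\|_s\leq Ce^{2|t-s|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $A_t(p,\cdot)$ is continuous and equivariant for two proper cocompact actions of $\Lambda$, so it is a quasi-isometry. Its constants are locally uniform on $\cM$, which gives (i). The difference in (ii) does not change when $q$ is moved by $\Lambda$, so we may assume that $d_s(p,q)$ is at most the diameter of $g_sY$. Then (ii) follows from (i), since distances and norms change by a factor at most $e^{|t-s|}$ between the times $s$ and $t$.
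\end{proof}

\begin{lemma}
\label{lem:H}
Let $Y$ be generic. There is a continuous map $H^+:\hat Y\to(E^+)^*$, constant on vertical segments and satisfying $H^+(\gamma p)=H^+(p)+\rho^+\gamma$, with the following properties.
\begin{enumerate}[(i)]
\item For $c\in E^+$, we have $\langle c,A_t(p,q)\rangle\to\langle c,H^+(q)-H^+(p)\rangle$ as $t\to+\infty$ with $g_tY$ in any given compact set.
\item $H^+$ is not constant on any horizontal segment.
\item Let $f:\hat Y\to\R$ be continuous and constant on vertical segments, and assume that $f(\gamma p)=f(p)+\langle c,\gamma\rangle$ for some $c\in V$. Then $c\in E^+$ and $f-\langle c,H^+\rangle$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cK$ be a compact set, which we may assume to have non-empty interior. By equidistribution, the waiting time after $t$ for the next visit to $\cK$ is $o(t)$. Thus any two visiting times $s<t$ are joined by a chain of visiting times $s=s_0<\dots<s_n=t$ with $s_{j+1}-s_j=o(s_j)$, and with $s_j\geq s+j$ for $j<n$. By Lemma \ref{lem:AJ}, for $c\in E^+$ and $s$ large,
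\[ |\langle c,A_t(p,q)-A_s(p,q)\rangle|\leq\sum_{j<n}Ce^{2(s_{j+1}-s_j)}\|c\|_{s_j}\leq\sum_{j\geq0}e^{-(s+j)/2}. \]
So the limit in (i) exists uniformly in $p,q$, and it defines a continuous equivariant map $H^+$, up to an additive constant. If $p,q$ lie on a vertical segment, then $d_t(p,q)$ is bounded for $t\geq0$. Since $\|c\|_t\to0$, the limit vanishes by Lemma \ref{lem:AJ}(i).

To prove (ii), consider the set of points, other than cone points, near which $H^+$ is constant. It is open, $\Lambda$-invariant, and a union of vertical leaves. If (ii) failed, it would be non-empty, and by minimality it would contain all the points other than the cone points. Then $H^+$ would be constant, contradicting equivariance.

To prove (iii), take $t_k\to\infty$ such that $g_{t_k}Y$ converges. Represent a basis of the homology of the limit surface by loops made of horizontal and vertical segments. This gives bases $(\gamma_{j,k})_j$ of $\Lambda$, represented in $Y$ by loops made of vertical segments and of a bounded number of horizontal segments of length $O(e^{-t_k})$. Since $f$ is uniformly continuous, $\langle c,\gamma_{j,k}\rangle\to0$. Hence $\|c\|_{t_k}\to0$, and $c\in E^+$. The function $f-\langle c,H^+\rangle$ descends to $Y$, and is constant by minimality.
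\end{proof}

We denote by $L^+(p)\subseteq\hat Y$ the level set of $H^+$ through $p$. If $Y$ is bi-generic we also have a map $H^-$, constant on horizontal segments, with level sets $L^-(p)$. In that case $(\rho^+,\rho^-)$ is an isomorphism, so $(H^+,H^-)$ is a proper map, and its \emph{fibres}
\[ \Phi(p):=L^+(p)\cap L^-(p) \]
are compact and have uniformly bounded diameter.

\subsubsection*{The map $h$}
Assume that $S$ is generic. By \eqref{eq:transverse}, $\rho^+$ maps $\Lambda_0$ isomorphically onto a lattice. Therefore $H^+$, lifted to $\tilde S$, descends to a continuous map
\[ h:W\to(E^+)^*/\rho^+(\Lambda_0)\simeq\T^2. \]
The covering $\tilde S\to W$ sends each level set of $H^+$ in $\tilde S$ homeomorphically onto a level set of $h$, and commutes with the flows. So it suffices to prove Theorem \ref{thm:main} for the level sets in $\tilde S$.

\section{Proof of the main result}
\label{sc:main}

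We will prove Theorem \ref{thm:main} whenever $S$ is generic. The proof rests on two propositions, which are proved in Sections \ref{sc:bounded} and \ref{sc:block}. The first one says that, at suitable times, renormalization gathers any compact part of a level set near a single fibre.

\begin{proposition}[Bounded times]
\label{prop:bounded}
Let $S$ be any generic surface in $\cM$. For $\mu$-a.e. $Y$ there are times $t_k\to\infty$ with $g_{t_k}S\to Y$ and with the following property. Let $p_k,q_k$ belong to a fixed compact subset of $\hat S$ and satisfy $H^+(p_k)=H^+(q_k)$. If, for some choice of the lifts $\psi_k$, we have $\psi_k(p_k)\to z$ along a subsequence, then the distance from $\psi_k(q_k)$ to $\Phi(z)$ tends to zero along this subsequence.
\end{proposition}

\begin{proposition}[Positive block]
\label{prop:block}
Every subset of $\cM$ of full measure contains a bi-generic surface $Y$ with the following property. There are a point $z\in\hat Y$, rectangles $R,R'\subseteq\hat Y$ and crossings $D_1,\dots,D_r$ of $R$ by $R'$, not all of the same sign, such that
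\[ \Phi(z)\subseteq\Int D_1\cup\dots\cup\Int D_r. \]
\end{proposition}

The next lemma transfers information from one fibre of $Y$ to almost every level set of $S$.

\begin{lemma}
\label{lem:transfer}
Let $S$, $Y$ and $(t_k)$ be as in Proposition \ref{prop:bounded}, and let $U\subseteq\hat Y$ be an open set containing a fibre. For a.e. $p\in\hat S$ we can choose a subsequence and the lifts $\psi_k$ so that, for every compact set $K\subseteq L^+(p)$, we have $\psi_k(K)\subseteq U$ for all large $k$.
\end{lemma}

\begin{proof}
Since $(H^+,H^-)$ is continuous and proper, there is a small closed disc $O\subseteq\hat Y$ such that $\Phi(z)\subseteq U$ for all $z\in O$. Let $G_k$ be the projection of $\psi_k^{-1}(O)$ to $S$. Its area tends to that of $O$.

Lift the indicator functions of the sets $G_k$ to the orientation cover of $S$. They are asymptotically invariant in $L^2$ under the vertical flow, because flowing for a time $s$ in $S$ moves points by $|s|e^{-t_k}$ in $g_{t_k}S$. By ergodicity, they converge weakly to a positive constant. Hence every set of positive area meets $G_k$ for all large $k$, and so a.e. point of $S$ belongs to infinitely many $G_k$.

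If $p$ projects to such a point, choose the subsequence and the lifts so that $\psi_k(p)\in O$. If $q_k\in K$ and $\psi_k(q_k)\notin U$ for infinitely many $k$, we contradict Proposition \ref{prop:bounded} along a subsequence for which $\psi_k(p)$ converges.
\end{proof}

Let $\R_+^2$ be the set of vectors with positive entries, endowed with the \emph{projective metric}
\[ \dproj(u,v)=\left|\log\frac{u_1v_2}{u_2v_1}\right|, \]
which vanishes exactly when $u$ and $v$ are proportional. We use the following result of G. Birkhoff \cite{Bir}.

\begin{lemma}
\label{lem:birkhoff}
A non-negative matrix with no zero row does not increase $\dproj$. A positive matrix $M$ contracts $\dproj$ by a factor $\kappa(M)<1$, and $M(\R_+^2)$ has finite diameter.
\end{lemma}

An invariant Radon measure $m$ on $\tilde S$ is locally the product of a transverse measure and the vertical length. We write $\bar m(I)$ for the transverse measure of a horizontal segment $I$, and $\bar m(R)$ for that of any section of a rectangle $R$.

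Let $L\subseteq\hat S$ be a level set of $H^+$, and let $\tilde L$ be its preimage in $\tilde S$. A \emph{test segment} for $L$ is a compact horizontal segment in $\tilde S$, without cone points, whose endpoints are not in $\tilde L$. By Lemma \ref{lem:H}(ii), an invariant Radon measure carried by $\tilde L$ is determined by the transverse measures of the test segments.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Choose $Y$ satisfying the conclusions of both Propositions \ref{prop:bounded} and \ref{prop:block}. Approximate $R$ and $R'$ by rectangles in $g_{t_k}\hat S$. Seen in $\hat S$, these are rectangles $R_k,R_k'$ of width $O(e^{-t_k})$, with crossings $D_{1,k},\dots,D_{r,k}$ having the same signs as $D_1,\dots,D_r$.

Apply Lemma \ref{lem:transfer} to a neighbourhood $U$ of $\Phi(z)$ whose closure lies in $\bigcup_j\Int D_j$. For a.e. $p$, after passing to a subsequence and choosing the lifts, the level set $L=L^+(p)$ satisfies
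\begin{equation}
\label{eq:exhaust}
K\subseteq\bigcup_{j}\Int D_{j,k}\qquad\text{for every compact } K\subseteq L \text{ and all large } k.
\end{equation}
We fix such a point $p$. By \eqref{eq:exhaust}, $L$ contains no cone point, so all the trajectories in $\tilde L$ are regular. We denote by $R_k^+$ the lift of $R_k$ to $\tilde S$ on which the flow follows the chosen orientation, by $R_k^-$ the other lift, and similarly for $R_k'$.

Let us first prove density. Given $q,q'\in\tilde L$ and $k$ large, $q$ belongs to a lift of $R_k$ and $q'$ to a lift of $R_k'$. Since both signs occur, the second lift crosses the first one. So the trajectory of $q'$ meets the section of the first lift through $q$, and passes within $O(e^{-t_k})$ of $q$.

We now prove uniqueness. Let $m\neq0$ be an invariant Radon measure carried by $\tilde L$, and consider the column vectors
\[ v_k=\big(\bar m(R_k^+),\bar m(R_k^-)\big),\qquad v_k'=\big(\bar m(R_k'^{+}),\bar m(R_k'^{-})\big). \]
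Let $I$ be a test segment. For $k$ large, every point of $I\cap\tilde L$ belongs to a section of $R_k^+$ or $R_k^-$, and this section is too short to reach the endpoints of $I$. Therefore
\begin{equation}
\label{eq:count}
\bar m(I)=n_k^+(I)\,\bar m(R_k^+)+n_k^-(I)\,\bar m(R_k^-),
\end{equation}
where $n_k^\pm(I)$ is the number of sections of $R_k^\pm$ contained in $I$. These numbers, and the range of $k$ for which \eqref{eq:count} holds, do not depend on $m$.

Apply \eqref{eq:exhaust} to the intersection of $L$ with the closed unit ball around $p$. For $k$ large, this ball contains the sections of $R_k$ and $R_k'$ through $p$. Since $L$ is a union of vertical leaves, it follows that $L\cap R_k\subseteq\bigcup_jD_{j,k}$, and that $L$ avoids the vertical sides of $R_k'$. The first fact gives
\[ v_k=Mv_k',\qquad M:=\begin{pmatrix}r_+&r_-\\ r_-&r_+\end{pmatrix}, \]
where $r_\pm\geq1$ is the number of crossings $D_j$ of sign $\pm$. By the second fact, the sections of $R_k'^{\pm}$ are test segments. Passing to a sparser subsequence, we may assume by \eqref{eq:count} that
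\[ v_k=Mv_k',\qquad v_k'=B_kv_{k+1},\qquad\text{for all } k\geq1, \]
with non-negative matrices $B_k$ independent of $m$. Each $B_k$ is non-zero, because $p\in L\cap R_k'$. It commutes with the exchange of the coordinates, because $\tilde L$ is invariant under the deck involution of $\tilde S\to\hat S$. In particular, it has no zero row.

By \eqref{eq:count}, $v_k\neq0$ for all large $k$. The relations above then show that all the vectors $v_k$ are positive, and that
\[ v_k\in\mathcal{C}_k:=\bigcap_{n\geq k}MB_k\,MB_{k+1}\cdots MB_n(\R_+^2). \]
By Lemma \ref{lem:birkhoff}, the term of index $n$ in this intersection has diameter $O(\kappa(M)^{n-k})$. Hence $\mathcal{C}_k$ is a ray. It is spanned by $(1,1)$, which is an eigenvector of all the matrices involved. Let $I_0$ be a section of $R_1'^{+}$, so that $\bar m(I_0)>0$. For every test segment $I$ and $k$ large, \eqref{eq:count} now yields
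\[ \frac{\bar m(I)}{\bar m(I_0)}=\frac{n_k^+(I)+n_k^-(I)}{n_k^+(I_0)+n_k^-(I_0)}. \]
Thus $m$ is determined up to a multiplicative constant.

It remains to prove existence. Let $w>0$ be a continuous probability density on $W$. Disintegrate the corresponding probability measure along $h$, and divide the conditional measures by $w$. This writes the area as $\int m_\xi\,d\nu(\xi)$, where $m_\xi$ is a non-zero locally finite measure on $h^{-1}(\xi)$, carried by regular trajectories for a.e. $\xi$. Both $h$ and the area are invariant. By uniqueness of the disintegration, a.e. $m_\xi$ is invariant under the rational times of the flow, and thus under all times by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:components}]
For $\nu$-a.e. $\xi$, the restriction of $m_\xi$ to any invariant set is an invariant Radon measure on $h^{-1}(\xi)$, and hence a multiple of $m_\xi$. So $m_\xi$ is ergodic.
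\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The invariant map $h$ is a.e. constant for any ergodic measure, which is the first assertion.

For $Y$ bi-generic, let $\Delta(Y)$ be the supremum of the diameters of the fibres. The orientation cover of $Y$ is tiled by finitely many zippered rectangles, whose vertical sides lie on singular leaves, and this tiling persists on nearby surfaces. Lift it to $\tilde Y$. Let $N(Y)$ be the largest number of tiles whose projections meet a common ball of radius $\Delta(Y)+1$ in $\hat Y$. We choose $N$, depending only on $\cM$, such that the set $\{Y\mid N(Y)\leq N\}$ is not null.

Given a generic $S$, take $Y$ in this set satisfying the conclusion of Proposition \ref{prop:bounded}. Let $L$ be any level set of $H^+$ in $\hat S$. For every compact $K\subseteq L$, the upper limit of the $d_{t_k}$-diameters of $K$ is at most $\Delta(Y)$. Indeed, we can always choose the lifts so that $\psi_k(p_k)$ stays in a compact set.

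Let $I_0,\dots,I_N$ be test segments for $L$. For $k$ large, at most $N$ tiles of $g_{t_k}\tilde S$ meet $\tilde L\cap\bigcup_jI_j$, and their widths in $\tilde S$ are $O(e^{-t_k})$. Let $m$ be an invariant Radon measure carried by $\tilde L$. As in \eqref{eq:count}, each $\bar m(I_j)$ is a linear combination of the transverse measures of these tiles, with coefficients independent of $m$. Here a horizontal side is counted with the tile above it, and the vertical sides have measure zero.

Thus any $N+1$ of the functionals $m\mapsto\bar m(I)$ are linearly dependent on the vector space spanned by these measures. Since these functionals separate its points, this space has dimension at most $N$. Ergodic measures which are pairwise non-proportional are mutually singular, and hence linearly independent. This finishes the proof.
\end{proof}

\section{Bounded times}
\label{sc:bounded}

In this section we prove Proposition \ref{prop:bounded}. The rotations of a given table may form a null subset of $\cM$, so we cannot rely on recurrence to a set where the Oseledets estimates are uniform. We use a maximal inequality instead.

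Let $S$ be generic. Choose $c_i^+\in E_i^+\setminus\{0\}$ and $c_i^-\in V_i\setminus E_i^+$, for $i=1,2$. Each of the four functions
\[ \ell(t)=\mp\log\|c_i^\pm\|_t \]
is $1$-Lipschitz and satisfies $\ell(t)/t\to\lambda$. Set $\delta=1/15$. Given $\tau>0$ and a compact set $\cK\subseteq\cM$ containing $S$, we say that $t>0$ is \emph{good} if $g_tS\in\cK$ and the following holds for all $s\geq0$.
\begin{enumerate}[(a)]
\item $|\ell(s)-\ell(t)-\lambda(s-t)|\leq\delta|s-t|+\tau$, for each of the four functions $\ell$.
\item Between the times $s$ and $t$, the orbit of $S$ spends a time at most $\delta|s-t|$ outside $\cK$.
\end{enumerate}

\begin{lemma}
\label{lem:good}
For every $\varepsilon>0$ we can choose $\tau$ and $\cK$ so that the good times have lower density at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
Let $\beta_\tau(Y)=\tau^{-1}\log\sup_{c\neq0}\|c\|_\tau/\|c\|_0$. This function is continuous and bounded by $1$ on $\cM$, and it tends to $\lambda$ in $L^1(\mu)$ as $\tau\to\infty$. Since the cocycle is symplectic, it has the same norm as its inverse, and so
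\[ \ell_\tau(t):=\frac{\ell(t+\tau)-\ell(t)}{\tau}\leq\beta_\tau(g_tS). \]
Moreover,
\begin{equation}
\label{eq:primitive}
\left|\int_t^s\ell_\tau-\big(\ell(s)-\ell(t)\big)\right|\leq\tau,
\end{equation}
so the time averages of $\ell_\tau$ tend to $\lambda$. Using $|x|=2\max(x,0)-x$ and equidistribution, we see that the upper limit of the time averages of $|\ell_\tau-\lambda|$ is at most $2\int|\beta_\tau-\lambda|\,d\mu$.

Fix $0<\eta<\min(\delta/2,\varepsilon\delta/4)$. We can therefore choose $\tau$ and $\cK$ so that the function
\[ \Xi(t)=\mathbf{1}_{\cM\setminus\cK}(g_tS)+\sum_\ell|\ell_\tau(t)-\lambda| \]
satisfies $\int_0^T\Xi\leq\eta T$ for all large $T$. For such $T$, an interval which meets $[0,T]$ and on which the average of $\Xi$ exceeds $\delta$ is contained in $[0,2T]$, because $2\eta<\delta$. By the Hardy-Littlewood inequality, the union of these intervals has measure at most $4\eta T/\delta\leq\varepsilon T$. Any $t\in(0,T]$ outside this union satisfies (b), and satisfies (a) by \eqref{eq:primitive}. Since $\cK$ is closed, (b) implies that $g_tS\in\cK$.
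\end{proof}

For a good time $t$, let $e_i^\pm(t)=c_i^\pm/\|c_i^\pm\|_t$. By (a),
\begin{equation}
\label{eq:decay}
\|e_i^\pm(t)\|_s\leq e^{\tau}e^{-(\lambda-\delta)|s-t|},\qquad\text{if } s\geq0 \text{ and } \pm(s-t)\geq0.
\end{equation}

\begin{lemma}
\label{lem:estimates}
There is $C>0$, depending only on $\tau$ and $\cK$, such that if $t$ is good, $g_sS\in\cK$ and $H^+(p)=H^+(q)$, then
\begin{align*}
|\langle e_i^+(t),A_s(p,q)\rangle|&\leq Ce^{-|s-t|/3}\qquad\text{for } s\geq t,\\
|\langle e_i^-(t),A_s(p,q)-A_0(p,q)\rangle|&\leq Ce^{-|s-t|/3}\qquad\text{for } 0\leq s\leq t.
\end{align*}
\end{lemma}

\begin{proof}
Let $s_0=s$. In the first case, let $s_{j+1}$ be the first visit to $\cK$ in $[s_j+1,\infty)$. In the second case, let $s_{j+1}$ be the last visit to $\cK$ in $[0,\max(s_j-1,0)]$, and stop when $0$ is reached. By (b), $|s_{j+1}-s_j|\leq1+\delta|s_{j+1}-t|$, and so
\[ |s_{j+1}-s_j|\leq2+2\delta|s_j-t|. \]
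As $\lambda-5\delta=1/3$, Lemma \ref{lem:AJ}(ii) and \eqref{eq:decay} give
\[ |\langle e_i^\pm(t),A_{s_{j+1}}(p,q)-A_{s_j}(p,q)\rangle|\leq C'e^{-|s_j-t|/3}\leq C'e^{-(|s-t|+j)/3}. \]
We conclude by summing over $j$. In the first case we also use that $\langle e_i^+(t),A_{s_j}(p,q)\rangle\to0$, by Lemma \ref{lem:H}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Fix $\varepsilon$, $\tau$ and $\cK$ as in Lemma \ref{lem:good}. Let $\Omega$ be the closed set of limit points of $g_tS$ as $t\to\infty$ along good times. A compact set disjoint from $\Omega$ has a neighbourhood which is not visited at large good times, so its measure is at most $\varepsilon$ by equidistribution. Hence $\mu(\Omega)\geq1-\varepsilon$, and it suffices to treat a bi-generic $Y\in\Omega$.

Take good times $t_k\to\infty$ with $g_{t_k}S\to Y$. Passing to a subsequence, we may assume that the vectors $e_i^\pm(t_k)$ converge to vectors $e_i^\pm\in H^1(Y,\R)$. Each pair $(e_1^\pm,e_2^\pm)$ is orthonormal, and by \eqref{eq:decay} it lies in the space $E^\pm$ of $Y$. So it is a basis of this space, and the four vectors form a basis of $H^1(Y,\R)$.

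Let $p_k,q_k$ be as in the statement, with $\psi_k(p_k)\to z$. Since $A_0(p_k,q_k)$ is bounded and $\|c_i^-\|_{t_k}\to\infty$, we have
\[ \langle e_i^-(t_k),A_0(p_k,q_k)\rangle\to0. \]
Lemma \ref{lem:estimates} with $s=t_k$ then shows that $\|A_{t_k}(p_k,q_k)\|_{t_k}$ is bounded. By Lemma \ref{lem:AJ}(i), the sequence $\psi_k(q_k)$ is bounded. Let $z'$ be one of its limit points.

Fix $n\geq1$ and a sign. By (b), for $k$ large there is $s_k\in[n,2n]$ such that $g_{t_k\pm s_k}S\in\cK$. Passing to the limit in Lemma \ref{lem:estimates} along a subsequence, we obtain $s\in[n,2n]$ such that
\[ g_{\pm s}Y\in\cK,\qquad|\langle e_i^\pm,A_{\pm s}(z,z')\rangle|\leq Ce^{-n/3}\quad\text{for } i=1,2. \]
Letting $n\to\infty$ and applying Lemma \ref{lem:H}(i) to $Y$ in both time directions, we get $H^\pm(z')=H^\pm(z)$. That is, $z'\in\Phi(z)$.
\end{proof}

\section{The positive block}
\label{sc:block}

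In this section we prove Proposition \ref{prop:block}. We first find a fibre contained in a single rectangle, and then a loop which produces crossings of both signs.

\subsection{A fibre inside a rectangle}

\begin{lemma}
\label{lem:small}
Every subset of $\cM$ of full measure contains a bi-generic surface which has a fibre contained in the interior of a rectangle.
\end{lemma}

\begin{proof}
The Veech surface $S_0$ has three horizontal cylinders. Two of them are the corridors, one in each copy of $P$, and the third consists of the trajectories bouncing between the vertical sides of the hole. Their core curves $\gamma_1,\gamma_2,\gamma_3$ cut $S_0$ into two pairs of pants $\Pi$ and $\Pi'$. We orient them as the boundary of $\Pi$, so that $\gamma_1+\gamma_2+\gamma_3=0$ in $\Lambda$. The subgroup $\Lambda_1=\Z\gamma_1+\Z\gamma_2$ has rank two and is primitive, isotropic and $\sigma$-invariant. The moduli of the cylinders are commensurable \cite{Vee}. Let $m_1=m_2$ and $m_3$ be positive integers proportional to them.

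\smallskip
\noindent\emph{Step 1: inserting long cylinders.}
Rotate $S_0$ so that the cylinders have slope $1$, and let $Y\in\cM$ be close to the resulting surface. The cylinders persist in $Y$. In a suitable chart, the core curve $\gamma_i:\R/\Z\to Y$ has constant velocity $(\xi_i,\eta_i)$, with $\xi_i,\eta_i>0$. For $n\geq1$, let
\[ Z_i=\{(x,y)\in\R^2\mid 0\leq x-y\leq nm_i\}/\Z(1,1), \]
with the flat structure given by the coordinates $(\xi_ix,\eta_iy)$. We define $Y_n$ by cutting $Y$ along each $\gamma_i$ and inserting $Z_i$. The point $\gamma_i(s)$ is glued to $(s,s)$ on the side of $\Pi$, and to $(s+nm_i,s)$ on the side of $\Pi'$.

Up to rescaling, $Y_n$ belongs to $\cM$. If $\cM=\cL$, this is because the construction keeps the symmetries. If $\cM$ is a closed orbit, the three cylinders are parallel and fill $Y$. We have added to a vector crossing each of them a horizontal vector proportional to its height, with the same factor for all three. So $Y_n$ is a linear image of $Y$.

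In period coordinates, the map $Y\mapsto Y_n$ keeps the imaginary parts and applies a multi-twist to the real parts. It is linear and invertible, so preimages of null sets are null. We can therefore fix a bi-generic $Y$ such that all the surfaces $Y_n$ are bi-generic and belong to the given set of full measure. We will show that $Y_n$ has the required property for $n$ large. In the rest of the proof, $H^\pm$ and $\rho^\pm$ refer to $Y$, and the constants do not depend on $n$.

Let $\pi^\pm:Y_n\to Y$ be the identity on $\Pi$ and $\Pi'$, and be given on $Z_i$ by
\[ \pi^+(x,y)=\gamma_i(x),\qquad\pi^-(x,y)=\gamma_i(y). \]
These maps are homotopy equivalences. The first sends vertical segments into vertical segments, and the second does the same for horizontal ones. Choose lifts $q\mapsto q^\pm$, from $\hat Y_n$ to $\hat Y$, which agree on a component $\hat\Pi$ of the preimage of $\Pi$, and send it to a component independent of $n$. By Lemma \ref{lem:H}(iii), applied to $Y_n$ in both time directions,
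\begin{equation}
\label{eq:samefibre}
q\in\Phi(p)\subseteq\hat Y_n\quad\Longrightarrow\quad H^+(q^+)=H^+(p^+)\ \text{ and }\ H^-(q^-)=H^-(p^-).
\end{equation}

\smallskip
\noindent\emph{Step 2: locating a fibre across the cylinders.}
Let $\br=(r_1,r_2,r_3):\hat Y_n\to\R^3$ be the continuous map which vanishes on $\hat\Pi$ and satisfies $dr_i=d(x-y)/(nm_i)$ on the lifts of $Z_i$, and $dr_i=0$ elsewhere. It takes values in the hexagonal graph
\[ \cG=\{\br\in\R^3\mid 0\leq r_1+r_2+r_3\leq1,\text{ and at least two of the } r_i \text{ are integers}\}. \]
Let $\Theta(\br)=\sum_im_ir_i\gamma_i\in V^*$. The kernel of $\Theta$ is spanned by the positive vector $(1/m_1,1/m_2,1/m_3)$. Hence
\begin{equation}
\label{eq:proper}
|\br'-\br|\leq C\big(1+|\Theta(\br'-\br)|\big)\qquad\text{for } \br,\br'\in\cG.
\end{equation}
Moreover, $\Theta$ is injective on $\cG$. Otherwise there would be $\br,\br'\in\cG$ with $r_i'>r_i$ for all $i$, and we would get
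\[ 1\geq\sum_i\lceil r_i'\rceil\geq3+\sum_i\lfloor r_i\rfloor\geq3. \]

Let $u=A_0(o,\cdot):\hat Y\to V^*$, for a fixed point $o$. Let $j:V^*\to\R^3$ give the algebraic numbers of passages from $\Pi$ to $\Pi'$ through the three curves $\gamma_i$. Its kernel is $\Lambda_1\otimes\R$. We claim that, for all $q\in\hat Y_n$,
\begin{equation}
\label{eq:shear}
u(q^+)-u(q^-)=n\Theta(\br(q))+O(1),\qquad j(u(q^\pm))=\br(q)+O(1).
\end{equation}
Indeed, passing through a lift of $Z_i$ from $\Pi$ to $\Pi'$ moves $q^+$ relative to $q^-$ by the deck transformation $nm_i\gamma_i$. So the first relation holds without error over $\Pi$ and $\Pi'$. It extends to the cylinders because $u(\hat\gamma_i(x))-u(\hat\gamma_i(y))=(x-y)\gamma_i+O(1)$ for every lift $\hat\gamma_i$ of $\gamma_i$. In the second relation, both sides count, up to a bounded error, the algebraic passages of a path from $o$ to $q^\pm$.

Let $q\in\Phi(p)$, and set $w^\pm=u(q^\pm)-u(p^\pm)$ and $\mathbf{s}=\br(q)-\br(p)$. The maps $H^\pm-\rho^\pm\circ u$ are periodic, and hence bounded. By \eqref{eq:samefibre} and \eqref{eq:shear},
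\[ \rho^\pm w^\pm=O(1),\qquad j(w^\pm)=\mathbf{s}+O(1),\qquad w^+-w^-=n\Theta(\mathbf{s})+O(1). \]
By \eqref{eq:transverse}, applied to $\Lambda_1$, the linear maps $(\rho^\pm,j)$ are injective. So $|w^\pm|\leq C(1+|\mathbf{s}|)$, and \eqref{eq:proper} gives $n|\Theta(\mathbf{s})|\leq C'(1+|\Theta(\mathbf{s})|)$. Thus, for $n$ large,
\begin{equation}
\label{eq:height}
\Theta(\br(q))-\Theta(\br(p))=O(1/n)\qquad\text{whenever } q\in\Phi(p).
\end{equation}

\smallskip
\noindent\emph{Step 3: choosing an extremal point.}
Let $\hat Z$ be a lift of $Z_1$ adjacent to $\hat\Pi$. It is an infinite strip with coordinates $(x,y)$, on which $q^+=\hat\gamma_1(x)$ and $q^-=\hat\gamma_1(y)$. We take the lift $\hat\gamma_1$ independent of $n$. The maps $f^\pm=H^\pm\circ\hat\gamma_1$ satisfy
\[ f^\pm(s+1)=f^\pm(s)+\rho^\pm\gamma_1. \]
By \eqref{eq:transverse}, there are linear forms $\zeta^\pm$ with $\zeta^\pm(\rho^\pm\gamma_1)=0$ and $\zeta^\pm(\rho^\pm\gamma_2)=1$. The functions $\zeta^\pm\circ f^\pm$ are continuous and $1$-periodic. Choose a \emph{maximum} point $x_0$ of $\zeta^+\circ f^+$ and a \emph{minimum} point $y_0$ of $\zeta^-\circ f^-$, with $|x_0-y_0-nm_1/2|\leq1$. Let $p=(x_0,y_0)\in\hat Z$, and let $q\in\Phi(p)$.

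As $n\to\infty$, the point $\br(p)$ tends to $(1/2,0,0)$. Since $\Theta|_\cG$ is proper and injective, \eqref{eq:height} shows that $\br(q)$ tends to the same limit, uniformly in $q$. So, for $n$ large, $q$ lies in a lift of $Z_1$ on which $\br$ takes the same values as on $\hat Z$. Such a lift is a translate of $\hat Z$ by an element of $\Lambda_1$, and $\gamma_1$ preserves $\hat Z$. Hence $q$ is the translate of a point $(x,y)\in\hat Z$ by $k\gamma_2$, for some $k\in\Z$. Now \eqref{eq:samefibre} reads
\[ f^+(x)+k\rho^+\gamma_2=f^+(x_0),\qquad f^-(y)+k\rho^-\gamma_2=f^-(y_0). \]
Applying $\zeta^+$ to the first equation gives $k\geq0$, and applying $\zeta^-$ to the second gives $k\leq0$. So $k=0$. Since $\rho^\pm\gamma_1\neq0$, the two equations then imply that $|x-x_0|$ and $|y-y_0|$ are at most a constant $C$. For $n$ large, the square of side $2C+2$ centred at $p$ is a rectangle in $\hat Z$, and it contains $\Phi(p)$ in its interior.
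\end{proof}

Combining this lemma with Proposition \ref{prop:bounded} and Lemma \ref{lem:transfer}, exactly as in the derivation of \eqref{eq:exhaust}, we obtain the following.

\begin{corollary}
\label{cor:exhaust}
Let $Y$ be generic. For a.e. $z\in\hat Y$, every compact subset of $L^+(z)$ is contained in the interior of a rectangle of arbitrarily small width.
\end{corollary}

\subsection{Odd bigons}

An \emph{odd bigon} in $\hat Y$ is a loop avoiding the cone points, made of one horizontal and one vertical segment, whose linear holonomy is $-\textup{Id}$. Its two corners are transverse intersections. So it persists when the surface is perturbed, and also when one of the corners is moved slightly.

\begin{lemma}
\label{lem:bigon}
If $Y$ is generic, then $\hat Y$ contains an odd bigon.
\end{lemma}

\begin{proof}
The property is open and $g_t$-invariant, and the orbit of $Y$ is dense in $\cM$. So it suffices to find one surface with this property in the $SL(2,\R)$-orbit of $S_0$.

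\smallskip
\noindent\emph{Step 1: an affine pseudo-Anosov map acting trivially on homology.}
Results of this kind are due to W. P. Hooper and B. Weiss \cite{HoW}. We include a short proof. Let $\Gamma$ be a finite-index subgroup of the affine group of $S_0$ which commutes with $\sigma$, fixes a fixed point $w$ of $J$, and is identified by the derivative with a torsion-free lattice in $PSL(2,\R)$. It is a non-abelian free group.

We claim that $\Gamma$ does not act faithfully on $V_i$. Apply \S\ref{sc:oseledets} to the closed orbit of $S_0$, and consider the circle of radius $t$ around $S_0$ in its Teichm\"uller disc. For some arbitrarily large values of $t$, a fixed positive proportion of this circle lies within a fixed distance of the $\Gamma$-orbit of the centre, and has Hodge norm within a factor $e^{3t/4}$ of that of the centre. A ball of fixed radius contains a proportion $O(e^{-2t})$ of the circle. Hence at least $ce^{2t}$ elements of $\Gamma$, with $c>0$, act on $V_i$ with norm $O(e^{3t/4})$. But $SL(2,\Z)$ contains only $O(e^{3t/2})$ such matrices, which proves the claim.

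Two non-trivial normal subgroups of a free group intersect non-trivially, and a non-trivial normal subgroup of a lattice contains a hyperbolic element. So there is a pseudo-Anosov map $\phi\in\Gamma$ acting trivially on $V_1\oplus V_2$. After replacing $\phi$ by its square, we can choose $Y_*$ in the orbit of $S_0$ so that the derivative of $\phi$ at $w$ is $g_T$, with $T>0$. The horizontal leaf $\mathcal{H}$ and the vertical leaf $\mathcal{V}$ of $Y_*$ through $w$ avoid the set $\Sigma$ of cone points, and are dense.

\smallskip
\noindent\emph{Step 2: homoclinic loops.}
This step is close in spirit to \cite{Boy1}. Let
\[ \chi:\pi_1(Y_*\setminus\Sigma,w)\to\Lambda\times\Z/2\Z \]
record the homology class in $Y_*$ and the linear holonomy. It is onto, since a loop around a cone point has image $(0,1)$. Moreover, $\chi\circ\phi_*=\chi$ and $\chi\circ J_*=-\chi$. For $z\in\mathcal{H}\cap\mathcal{V}$, let $\alpha(z)$ be the loop which goes from $w$ to $z$ along $\mathcal{H}$ and returns along $\mathcal{V}$. Let $G$ be the set of the values $\chi(\alpha(z))$. Since $J$ preserves both leaves, $G=-G$.

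The set $G$ is closed under addition. Indeed, given $z$ and $z'$, the loop $\alpha(\phi^nz)$ has the same image under $\chi$ as $\alpha(z)$, and its vertical part is very short for $n$ large. In the product $\alpha(\phi^nz)\alpha(z')$, we slide this short segment along the horizontal part of $\alpha(z')$, without meeting $\Sigma$. The result is homotopic to a loop of the form $\alpha(z'')$.

The set $G$ also generates $\Lambda\times\Z/2\Z$. Indeed, every loop at $w$ is homotopic to a concatenation of horizontal and vertical segments, starting with a horizontal one and ending with a vertical one. By density, we can move these segments slightly so that they lie on $\mathcal{H}$ and $\mathcal{V}$. If $z_1,\dots,z_{2n-1}$ are the successive corners, the loop is homotopic to $\alpha(z_1)\alpha(z_2)^{-1}\cdots\alpha(z_{2n-1})$.

Therefore $G=\Lambda\times\Z/2\Z$. A loop $\alpha(z)$ with image $(0,1)$ lifts to an odd bigon in $\hat Y_*$.
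\end{proof}

\subsection{Construction of the block}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Let $Y$ be any bi-generic surface in the given set. By Lemma \ref{lem:bigon}, the corners of odd bigons form a non-empty open subset of $\hat Y$. Choose in it a point $z$ for which Corollary \ref{cor:exhaust} holds in both time directions. Let $\alpha_h\subseteq L^-(z)$ and $\alpha_v\subseteq L^+(z)$ be the sides of an odd bigon with corners $z$ and $z'$. Then $z'\in\Phi(z)$.

Choose a rectangle $R$ whose interior contains the compact set $\Phi(z)\cup\alpha_h\subseteq L^-(z)$. The compact set $L^+(z)\cap R$ is a union of vertical segments of full height. Each of them meets the section of $R$ through $z$ at a point of $\Phi(z)$. So $L^+(z)\cap R$ is at a positive distance from the vertical sides of $R$.

Now choose a rectangle $R'$, of width smaller than this distance, whose interior contains $(L^+(z)\cap R)\cup\alpha_v$. Every vertical segment of $L^+(z)\cap R$ then lies in a crossing of $R$ by $R'$. There are finitely many crossings, and their interiors cover $\Phi(z)$.

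Orient $R$ and $R'$ so that their orientations agree at $z$. Since $\alpha_h\subseteq R$, $\alpha_v\subseteq R'$ and the holonomy of the bigon is $-\textup{Id}$, the orientations disagree at $z'$. Thus the crossings containing $z$ and $z'$ have opposite signs.
\end{proof}

\end{document}
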